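\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{quest}[thm]{Question}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title{Jacobians of curves on very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Jacobian of every curve on a very general surface of
degree $d\ge7$ in $\PP^3$ has a simple factor of dimension at least
$\lfloor (d-2)^2/8\rfloor$. For hypersurfaces of large degree in $\PP^n$
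we obtain a bound $c_nd^2$, where the exponent is optimal, and an
analogous bound for the Hodge structures of subvarieties of any
dimension. The same argument shows that a variety admits only finitely
many non-constant rational maps to such a hypersurface.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

How far can the Jacobian of a curve on a very general hypersurface
decompose up to isogeny? For an irreducible curve $C$, let $s(C)$ be the
largest dimension of a simple factor of the Jacobian of its
normalization. Let $\sigma(n,d)$ be the minimum of $s(C)$ over all curves
on a very general complex hypersurface $X$ of degree $d$ in $\PP^n$, where
$n\ge3$.

Much is known about the dimension of the whole Jacobian. If $d\ge2n$, a
curve $C\subset X$ of geometric genus $g$ satisfies
\begin{equation}\label{eq:CE}
2g-2\ge\deg C,
\end{equation}
by Clemens and Ein \cite{Cl,Ei}. For $n=3$ and $d\ge5$, Xu \cite{Xu}
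proved Harris' conjecture that the least genus is $\binom{d-1}2-3$. For
recent bounds on curves through prescribed general points, see
\cite{CLM}.

These results give only $\sigma(n,d)\ge1$. A large genus says little
about simple factors: Ekedahl and Serre \cite{ES} found curves of genus up
to $1297$ with $s(C)=1$. Monodromy shows that a very general member of a
very ample linear system on a regular surface has simple Jacobian (see
\cite{CG}), but it does not control the special members. Nor can all the
factors be large. Every abelian variety is a factor of the Jacobian of a
curve in $\PP^{n-1}$, hence, by a finite projection $X\to\PP^{n-1}$, of a
curve on $X$. We have not found this isogeny form of Harris' question in
print, and we know of no earlier bound better than $\sigma(n,d)\ge1$.

We determine the order of growth of $\sigma(n,d)$. For surfaces of degree
$d\ge7$, Theorem \ref{thm:surf} gives
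\[
\Big\lfloor\frac{(d-2)^2}8\Big\rfloor\le\sigma(3,d)\le\binom{d-1}2-3 .
\]
For every $n$, Theorem \ref{thm:main} gives an explicit $c_n>0$ such that
\[
c_nd^2\le\sigma(n,d)<d^2/2\qquad\text{for all large } d .
\]
No restriction is placed on the degree or the singularities of the
curves. We do not determine the exact value of $\sigma(n,d)$, or its
leading constant; see Question \ref{q}.

Theorem \ref{thm:main} also treats subvarieties $Y\subset X$ of any
dimension $r$: the cohomology of a resolution of $Y$ contains an
irreducible Hodge structure with $h^{r,0}$ of order at least $d^{r+1}$.
In the same spirit, Deligne \cite[\S7]{De1} showed that a very general
surface of degree at least $5$ in $\PP^3$ is not dominated by a product of
curves (see also \cite{Scho}). Theorem \ref{thm:prod} extends this to all
surfaces contained in $X$, for $d$ large. It follows that
$X(K)\setminus X(\C)$ is finite for every function field $K$ over $\C$
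(Corollary \ref{cor:fin}). Such finiteness is known for varieties with
ample cotangent bundle \cite{NS}, but smooth hypersurfaces of dimension at
least two have no symmetric differentials \cite{Sa}.

All these statements come from a comparison between $r$-dimensional
subvarieties of $X$ and hypersurfaces in $\PP^{r+1}$ of degree
proportional to $d$ (Theorem \ref{thm:transfer}). It uses two known
techniques. That of Riedl and Yang \cite{RY} turns a single subvariety
into a covering family on a hypersurface of larger dimension. That of
Ciliberto and Zaidenberg \cite[Proposition 2.1 and \S3]{CZ} bounds the
genus of a divisor by degenerating the hypersurface to a scroll, on which
the limit divisor cannot be a union of rulings. We apply the latter to a
divisor swept out by the covering family. This produces a covering family
on the base of the scroll, so the step can be repeated. Each step may
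introduce a double cover. We allow these to accumulate and remove them at
the end by taking a trace.

Section \ref{sec:classes} sets up the properties that survive these
operations, and \S\ref{sec:scrolls} contains the descent. Simple factors
are bounded in \S\ref{sec:factors}, and products of curves are treated in
\S\ref{sec:prod}.

\section{Closed classes of varieties}\label{sec:classes}

\subsection{Generalities on closed classes}

We work over $\C$. Varieties are reduced and irreducible, and \emph{very
general} means outside a countable union of proper closed subsets. Fix
$r\ge1$. A class $\cC$ of projective varieties of dimension $r$ will be
called \emph{closed} if it satisfies the following conditions.
\begin{itemize}
\item[(C1)] A projective variety of dimension $r$ which is rationally
dominated by a member of $\cC$ belongs to $\cC$.
\item[(C2)] In a projective family over a base of finite type, the points
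whose reduced fibre belongs to $\cC$ form a countable union of
constructible sets.
\item[(C3)] Let $\cY\to T$ be a projective morphism from a variety onto a
smooth curve. If a very general fibre belongs to $\cC$, then so does every
irreducible component of every fibre.
\end{itemize}

Let $\cC$ be closed. By (C2), the members of $\cC$ in $\PP^j$ are
parametrized by countably many irreducible locally closed subsets of Chow
varieties. Denote their closures by $M_1,M_2,\dots$. By (C3), every
component of a cycle in $M_i$ belongs to $\cC$. Since $M_i$ is projective,
the hypersurfaces of degree $d$ containing a member of $\cC$ form a
countable union of closed sets. So either all of them contain a member, or
a very general one contains none.

We say that a projective algebraic set is \emph{covered by $\cC$} if it is
a union of subvarieties belonging to $\cC$.

\begin{lem}\label{lem:cov}
Let $\cC$ be a closed class.
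\begin{itemize}
\item[(a)] If a very general point of a projective variety $Z$ lies on a
member of $\cC$ contained in $Z$, then $Z$ is covered. The irreducible
components of a covered set are covered.
\item[(b)] In a flat family $\cZ\subset B\times\PP^j$, the points $b\in B$
with $Z_b$ covered form a countable union of closed sets.
\item[(c)] If a very general hypersurface of degree $d$ in $\PP^j$ is
covered, then so is every hypersurface of degree at most $d$ in $\PP^j$.
\item[(d)] A covered variety of dimension greater than $r$ contains a
covered prime divisor.
\end{itemize}
\end{lem}

\begin{proof}
(a) For each $i$, the cycles of $M_i$ supported in $Z$ sweep out a closed
subset of $Z$. By Baire's theorem one of these subsets is $Z$. For the
second assertion, apply the first to the points lying on only one
component.

(b) For a finite set $I$ of indices, let $\cZ_I\subset\cZ$ consist of the
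pairs $(b,x)$ such that $x$ lies on a cycle of $\bigcup_{i\in I}M_i$
supported in $Z_b$. This set is closed. The flat morphism $\cZ\to B$ is
open, so the points $b$ with $\{b\}\times Z_b\subset\cZ_I$ form a closed
set. By the proof of (a), the union of these sets over all $I$ is the
locus in question.

(c) By (b), all divisors of degree $d$ are covered. Add hyperplanes to the
given hypersurface and use (a).

(d) By the proof of (a), the variety $Z$ is dominated by a variety $\cV$
with a morphism $\cV\to B$ whose general fibre embeds in $Z$ as a union of
members of $\cC$. Let $v\in\cV$ be a general point, lying over $b\in B$.
Then $T_bB$ surjects onto the normal space in $Z$ of the fibre at $v$.
Choose a subvariety $B'\subset B$ of dimension $\dim Z-r-1$, smooth at
$b$, whose tangent space injects into this normal space. The component of
$\cV\times_BB'$ through $v$ sweeps out a prime divisor, which is covered
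by (a).
\end{proof}

\subsection{Correspondences of bounded degree}

For $k\ge1$, let $\cC^{(k)}$ be the class of projective varieties $V$ of
dimension $r$ for which there are dominant rational maps
\begin{equation}\label{eq:corr}
V\stackrel{p}{\dashleftarrow}Y\stackrel{q}{\dashrightarrow}Z,
\qquad \dim Y=r,\quad Z\in\cC,\quad \deg q\le k .
\end{equation}
If $\cC$ is closed, then $\cC^{(1)}=\cC$.

\begin{lem}\label{lem:k}
If $\cC$ is closed, then so is $\cC^{(k)}$. A variety with a generically
finite dominant map of degree at most $2$ to a member of $\cC^{(k)}$
belongs to $\cC^{(2k)}$.
\end{lem}

\begin{proof}
Condition (C1) is clear. In \eqref{eq:corr} we may replace $Y$ by its
image in $V\times Z$. The diagrams are then parametrized by countably many
constructible sets, and (C2) follows from Chevalley's theorem.

For (C3), let $\cV\to T$ have very general fibre in $\cC^{(k)}$, and let
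$V_0$ be a component of a fibre. One of the parameter spaces of diagrams
dominates $T$. So after a finite base change there are projective families
$\cY,\cZ$ over $T$, with very general fibre of $\cZ$ in $\cC$, and
generically finite dominant rational maps
$\cV\dashleftarrow\cY\dashrightarrow\cZ$ over $T$, the second of degree at
most $k$.

Choose a prime divisor over $V_0$ on the normalization of $\cV$, and
extend its valuation to a valuation $w$ of $\C(\cY)$. The restriction of
$w$ to $\C(\cZ)$ is divisorial and non-trivial on $\C(T)$. It is therefore
given by a component $Z_0$ of a fibre of a birational model of $\cZ$,
projective over $T$. By (C1) and (C3), $Z_0\in\cC$. The residue field of
$w$ is finite over $\C(V_0)$, and has degree at most $k$ over $\C(Z_0)$.
Thus $V_0\in\cC^{(k)}$.

For the last assertion, given $V'\dashrightarrow V$ of degree at most $2$,
replace $\C(Y)$ by a compositum of $\C(Y)$ and $\C(V')$ over $\C(V)$.
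\end{proof}

The next lemma is the usual trace argument, going back to Mumford
\cite{Mu}; cf.\ \cite{Ba}.

\begin{lem}\label{lem:trace}
Let $\cC$ be closed and let $E\in\cC^{(k)}$ be smooth. Assume that any $k$
distinct points of $E$ impose independent conditions on $H^0(E,K_E)$, and
that $H^{r,0}(E)$ is contained in an irreducible Hodge substructure
$A\subset H^r(E,\Q)$. Then $A$ embeds in $H^r(Z,\Q)$ for some smooth
$Z\in\cC$.
\end{lem}

\begin{proof}
In \eqref{eq:corr} we may take $Z$ smooth and $Y$ a resolution of a
subvariety of $E\times Z$. A general fibre of $q$ consists of points
$y_1,\dots,y_l$, with $l\le k$, at which $p$ and $q$ are \'etale. Their
images in $E$ are distinct. Choose an $r$-form $\omega$ on $E$ vanishing
at $p(y_2),\dots,p(y_l)$ but not at $p(y_1)$. Then $q_*p^*\omega\ne0$. So
the morphism of Hodge structures $q_*p^*\colon A\to H^r(Z,\Q)$ is non-zero,
hence injective.
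\end{proof}

\subsection{Varieties with small simple factors}

For a smooth projective variety $Y$ of dimension $r$, put
\[
s(Y)=\max\{h^{r,0}(A)\ :\ A\subset H^r(Y,\Q)
\text{ an irreducible Hodge substructure}\},
\]
with $s(Y)=0$ if $H^r(Y,\Q)=0$. This is a birational invariant, because
pull-back by a birational morphism is injective and its cokernel has no
$(r,0)$-part. So it is defined for singular varieties too. For curves it
agrees with the number in the Introduction.

We will use the following fact \cite[Proposition 7.5]{De1}.
\begin{itemize}
\item[(M)] For a polarized variation of integral Hodge structure, a
subgroup of finite index of the monodromy group lies in the Mumford--Tate
group of a very general fibre. In particular, it preserves all Hodge
substructures of that fibre.
\end{itemize}

\begin{prop}\label{prop:S}
For each $a\ge0$, the class $\cS_a$ of $r$-dimensional projective
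varieties $Y$ with $s(Y)\le a$ is closed.
\end{prop}

\begin{proof}
Condition (C1) holds because pull-back by a surjective morphism of smooth
projective varieties is injective on rational cohomology.

For (C2) we may assume, after stratifying the base and resolving, that the
family is smooth. We have $s(Y)\le a$ if and only if the identity of
$H^r(Y,\Q)$ is a sum of idempotent Hodge endomorphisms, each of rank at
most $a$ on $H^{r,0}$. By \cite{CDK}, the locus where a given flat
endomorphism remains of Hodge type is algebraic. The ranks are locally
constant along these loci, and (C2) follows.

Let $\cY\to T$ be as in (C3), and fix $0\in T$. We may assume that $\cY$
is smooth. By (M), after a finite base change the variation $H^r(Y_t,\Q)$
is a direct sum of subvariations $A_i$ with $h^{r,0}(A_i)\le a$. By the
semistable reduction theorem \cite{KKMS} and (C1), we may further assume
that $Y_0$ is a reduced divisor with simple normal crossings. The limit
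mixed Hodge structure \cite{Schm} splits as
$H^r_{\lim}=\bigoplus_i A_{i,\lim}$.

Let $Z_1,\dots,Z_l$ be the components of $Y_0$. The weight spectral
sequence \cite{St} expresses $\mathrm{Gr}^W_rH^r_{\lim}$ as the middle
cohomology of a complex of polarizable Hodge structures of weight $r$,
\[
B'\longrightarrow B\oplus\bigoplus_{\nu}H^r(Z_\nu,\Q)\longrightarrow B'' .
\]
Here $B,B',B''$ are sums of groups $H^{r-2e}(W,\Q)(-e)$, where $e\ge0$ and
$W$ is a stratum of dimension less than $r$. They have no $(r,0)$-part.
Hence an irreducible $A\subset H^r(Z_\nu,\Q)$ with $A^{r,0}\ne0$ occurs in
$\mathrm{Gr}^W_rH^r_{\lim}$, and so in $\mathrm{Gr}^W_rA_{i,\lim}$ for some
$i$. It follows that
\[
h^{r,0}(A)\le\dim F^rA_{i,\lim}=h^{r,0}(A_i)\le a. \qedhere
\]
\end{proof}

\section{Descent along scrolls}\label{sec:scrolls}

\subsection{Scrolls with at most two branches in codimension one}

Let $\pi\colon P\to E$ be a $\PP^1$-bundle over a smooth projective
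variety of dimension $j-2\ge1$. Let $\mu\colon P\to\PP^j$ be a morphism
which embeds the fibres of $\pi$ as lines. We call $\Sigma=\mu(P)$ an
\emph{admissible scroll over $E$} if
\begin{itemize}
\item[(S1)] $\mu\colon P\to\Sigma$ is finite and birational;
\item[(S2)] the points with three or more preimages form a subset of
codimension at least $2$ in $\Sigma$.
\end{itemize}

\begin{exa}\label{ex:binary}
\emph{Scrolls over hypersurfaces.}
We use a particular projection of a Segre product; for general
projections, see \cite[\S3]{CZ}. Regard $\PP^j$ as the space of binary
forms of degree $j$. Multiplication is a finite morphism
$\mu\colon\PP^{j-1}\times\PP^1\to\PP^j$ with $\mu^*\cO(1)=\cO(1,1)$. Let
$E\subset\PP^{j-1}$ be a general hypersurface of degree $e\ge2$, and put
$P=E\times\PP^1$.

For $i=2,3$, the tuples $(f,\ell_1,\dots,\ell_i)$, where the $\ell_\nu$
are non-proportional linear factors of $f\in\PP^j$, form a variety of
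dimension $j$. The $i$ points $f/\ell_\nu\in\PP^{j-1}$ are distinct, so
they impose independent conditions on forms of degree $e$. Since $E$ is
general, the tuples with all $f/\ell_\nu\in E$ form a set of dimension at
most $j-i$. For $i=2$ this gives (S1), and for $i=3$ it gives (S2). Thus
$\mu(P)$ is an admissible scroll over $E$. Its degree is
$\cO(1,1)^{j-1}\cdot P=(j-1)e$.
\end{exa}

\begin{exa}\label{ex:dP}
\emph{Surface scrolls of every degree $d\ge7$.}
Let $G\subset\PP^5$ be the Grassmannian of lines in $\PP^3$, let $Q$ be a
smooth hyperplane section of $G$, and let $S\subset Q$ be a smooth quadric
section. Then $S$ is a quartic del Pezzo surface. Write it as the blow-up
of $\PP^2$ at five points, with hyperplane class
$H=-K_S=3\ell-e_1-\dots-e_5$.

Write $d=4a+b$ with $a\ge1$ and $3\le b\le6$, and choose $D$ as follows:
\[
\begin{array}{c|cccc}
b=D\cdot H&3&4&5&6\\ \hline
D&\ell&H&H+e_1&H+\ell-e_1\\
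\delta=b^2-4D^2&5&0&5&4
\end{array}
\]
In each case $|D|$ defines a birational morphism, so $aH+D$ is very ample.
Let $E\in|aH+D|$ be very general. Then $E\cdot H=d$ and
$E^2=(d^2-\delta)/4$. By adjunction,
\begin{equation}\label{eq:gE}
g(E)=\frac{(d-2)^2+4-\delta}8\ge\Big\lfloor\frac{(d-2)^2}8\Big\rfloor .
\end{equation}
The canonical class of $E$ is the restriction of $(a-1)H+D$, so the
canonical map is birational and $E$ is not hyperelliptic. Since
$H^1(S,\Q)=0$, the monodromy of the linear system is Zariski dense in the
symplectic group of $H^1(E,\Q)$ \cite[Th\'eor\`eme 5.10]{De2}. By (M), the
Jacobian of $E$ is simple.

Let $P\to E$ be the tautological family of lines, with its map $\mu$ to
$\PP^3$. The lines through a point $x\in\PP^3$ form a plane in $G$. As $Q$
contains no plane, this plane meets $Q$ in a line $L_x$, and distinct
points give distinct lines. Either $L_x$ meets $S$ in at most two points,
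or it is one of the $16$ lines of $S$. In both cases $L_x\cap E$ is
finite. So $\mu$ is finite and (S2) holds.

We have $\deg\mu\cdot\deg\Sigma=d$. If $\deg\mu=2$, then two lines on
$\Sigma$ pass through its general point, so $\Sigma$ is a plane or a
quadric and $d\le4$. Hence $\Sigma$ is an admissible scroll of degree $d$
over $E$.
\end{exa}

\subsection{From divisors to the base of a scroll}

The use of the Picard group in the following proof is that of
\cite[Proposition 2.1]{CZ}.

\begin{prop}\label{prop:descent}
Let $\cC$ be a closed class and let $\Sigma\subset\PP^j$ be an admissible
scroll of degree $d\ge4$ over $E$. Suppose that a very general
hypersurface of degree $d$ in $\PP^j$ contains a prime divisor covered by
$\cC^{(k)}$. Then $E$ is covered by $\cC^{(2k)}$.
\end{prop}

\begin{proof}
Join $X_0=\Sigma$ to a very general hypersurface by a pencil $\{X_t\}$.
Let $T\subset\PP^1$ be the open set where $X_t$ is reduced and
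irreducible; it contains $0$. For $a\ge1$, the spaces $H^0(X_t,\cO(a))$
have constant dimension. The linear systems $|\cO_{X_t}(a)|$ therefore
form a projective bundle $B_a\to T$. The universal divisor is flat over
$B_a$, because every $X_t$ is integral.

By Lemmas \ref{lem:cov}(b) and \ref{lem:k}, the divisors covered by
$\cC^{(k)}$ form a countable union of closed subsets of the $B_a$. For all
but countably many $t$, the hypersurface $X_t$ is smooth and contains a
covered divisor, and its Picard group is generated by $\cO(1)$. The last
fact is the Noether--Lefschetz theorem if $j=3$, and the Lefschetz theorem
if $j>3$. So one of our closed subsets dominates $T$. Being proper over
$T$, it meets the fibre over $0$. We obtain a divisor
$D\in|\cO_\Sigma(a)|$, with $a\ge1$, covered by $\cC^{(k)}$.

The divisor $\mu^*D$ has degree $a$ on the fibres of $\pi$. It thus has a
component $D'$ which dominates $E$, and $D'\to E$ is generically finite.
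By (S1), $D_0=\mu(D')$ is a component of $D$, so it is covered by
$\cC^{(k)}$. By (S2), the map $D'\to D_0$ has degree at most $2$.

Let $U\subset D'$ be a dense open set on which both maps are \'etale and
$\mu$ is at most two-to-one. Given $x\in U$, choose a member
$V\subset D_0$ of $\cC^{(k)}$ through $\mu(x)$. Let $V'$ be the closure of
a component of $U\cap\mu^{-1}(V)$ through $x$. Then $V'$ dominates $V$
with degree at most $2$, so $V'\in\cC^{(2k)}$ by Lemma \ref{lem:k}. The
image $\pi(V')$ has dimension $r$, hence belongs to $\cC^{(2k)}$, and it
contains $\pi(x)$. Now apply Lemma \ref{lem:cov}(a).
\end{proof}

\section{Bounding simple factors}\label{sec:factors}

\subsection{Curves on surfaces in $\PP^3$}

\begin{thm}\label{thm:surf}
Let $X\subset\PP^3$ be a very general surface of degree $d\ge7$. For every
irreducible curve $C\subset X$, the Jacobian of the normalization of $C$
has a simple factor of dimension at least $\lfloor(d-2)^2/8\rfloor$. In
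particular, it is not isogenous to a product of elliptic curves and
abelian surfaces.
\end{thm}

\begin{proof}
Let $E$ be the curve of Example \ref{ex:dP}. Take $r=1$ and
$\cC=\cS_{g(E)-1}$. Suppose that a very general surface of degree $d$
contains a member of $\cC$. Such a curve is itself a covered divisor, so
$E\in\cC^{(2)}$ by Proposition \ref{prop:descent}.

Since $E$ is not hyperelliptic, $K_E$ is very ample. Moreover $H^1(E,\Q)$
is irreducible. By Lemma \ref{lem:trace} it embeds in $H^1(Z,\Q)$ for some
$Z\in\cC$. Then $s(Z)\ge g(E)$, a contradiction. Thus $s(C)\ge g(E)$ for
all curves $C\subset X$, and we conclude by \eqref{eq:gE}.
\end{proof}

\subsection{From one subvariety to a covering family}

The following lemma is a case of the technique of Riedl and Yang
\cite{RY}. We include a proof.

\begin{lem}\label{lem:RY}
Let $\cC$ be a closed class of varieties of dimension $r\le n-1$, and put
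$N=2n-r-1$. If a very general hypersurface of degree $d$ in $\PP^n$
contains a member of $\cC$, then every hypersurface of degree $d$ in
$\PP^N$ is covered by $\cC$.
\end{lem}

\begin{proof}
Let $U_j$ be the vector space of forms of degree $d$ in $x_0,\dots,x_j$
vanishing at $o=(1:0:\dots:0)$. Let $Z_j\subset U_j$ consist of the forms
which vanish on some member of $\cC$ through $o$. This is a countable
union of closed sets. It is invariant under the stabilizer
$G_j\subset\mathrm{GL}_{j+1}$ of $o$, a connected group. By homogeneity,
it suffices to prove that $Z_N=U_N$.

Consider the pairs $(F,x)$, where $F$ is a form of degree $d$ on $\PP^n$
and $x$ lies on a member of $\cC$ contained in $\{F=0\}$. By hypothesis
they contain a variety of dimension at least $\dim U_n+1+r$. Projecting to
$\PP^n$, we see that $Z_n$ contains a closed subvariety of codimension at
most $n-1-r$ in $U_n$.

Let $\rho\colon U_{j+1}\to U_j$ be restriction to $x_{j+1}=0$. Then
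$\rho^{-1}(Z_j)\subset Z_{j+1}$. Suppose that $Z_j$ contains a closed
subvariety $W$ of codimension $c\ge1$, and put $W'=\rho^{-1}(W)$. This
variety is stable under translation by all multiples of $x_{j+1}$. If it
were $G_{j+1}$-invariant, it would be stable under translation by all
multiples of $x_1,\dots,x_{j+1}$. These span $U_{j+1}$, which contradicts
$c\ge1$.

So the irreducible constructible set $G_{j+1}W'\subset Z_{j+1}$ has
codimension at most $c-1$. By Baire's theorem its closure also lies in
$Z_{j+1}$. After $N-n=n-1-r$ steps the codimension is zero.
\end{proof}

\begin{thm}\label{thm:transfer}
Let $n\ge3$ and $1\le r\le n-1$. Put
\begin{equation}\label{eq:mk}
m=\Big\lfloor\frac{r!\,d}{(2n-r-2)!}\Big\rfloor,\qquad k=4^{\,n-r-1},
\end{equation}
and assume that $m\ge2$. Let $\cC$ be a closed class of varieties of
dimension $r$. If a very general hypersurface of degree $d$ in $\PP^n$
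contains a member of $\cC$, then every irreducible hypersurface of degree
$m$ in $\PP^{r+1}$ belongs to $\cC^{(k)}$.
\end{thm}

\begin{proof}
Put $N=2n-r-1$. For $r+1\le j\le N$, let
\[
d_j=m\,\frac{(j-1)!}{r!},\qquad k_j=2^{N-j}.
\]
We show by descending induction that every hypersurface of degree $d_j$ in
$\PP^j$ is covered by $\cC^{(k_j)}$. Since $d_N\le d$, the case $j=N$
follows from Lemmas \ref{lem:RY} and \ref{lem:cov}(c).

Assume the assertion for some $j\ge r+2$. By Lemma \ref{lem:cov}(d), every
smooth hypersurface of degree $d_j$ in $\PP^j$ contains a prime divisor
covered by $\cC^{(k_j)}$. Let $E\subset\PP^{j-1}$ be a general
hypersurface of degree $d_{j-1}$. Example \ref{ex:binary} gives an
admissible scroll over $E$ of degree $(j-1)d_{j-1}=d_j\ge4$. By
Proposition \ref{prop:descent}, $E$ is covered by $\cC^{(k_{j-1})}$. Lemma
\ref{lem:cov}(c) then gives the assertion for $j-1$.

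For $j=r+1$ we have $d_j=m$ and $k_j=k$. A variety of dimension $r$ which
is covered by a class belongs to that class.
\end{proof}

\subsection{Subvarieties of arbitrary dimension}

Let $E\subset\PP^{r+1}$ be a very general hypersurface of degree
$m\ge r+2$, and let $A_E=H^r_{\mathrm{prim}}(E,\Q)$. The Zariski closure
of the monodromy group contains the symplectic group of $A_E$ if $r$ is
odd, and the special orthogonal group if $r$ is even \cite{Be}. By (M),
the Mumford--Tate group of $A_E$ contains the same group, so $A_E$ is
irreducible. We have
\[
h^{r,0}(A_E)=\binom{m-1}{r+1},\qquad K_E=\cO_E(m-r-2).
\]
In particular, any $k$ distinct points impose independent conditions on
$H^0(E,K_E)$ when $m\ge k+r+1$.

\begin{thm}\label{thm:main}
Let $X\subset\PP^n$, $n\ge3$, be a very general hypersurface of degree
$d$, and let $1\le r\le n-1$. Define $m$ and $k$ by \eqref{eq:mk}, and
assume that $m\ge k+r+1$. Then every subvariety $Y\subset X$ of dimension
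$r$ satisfies
\[
s(Y)\ge\binom{m-1}{r+1}.
\]
In particular, if $m=\lfloor d/(2n-3)!\rfloor\ge4^{n-2}+2$, the Jacobian
of every curve on $X$ has a simple factor of dimension at least
$\binom{m-1}2$.
\end{thm}

\begin{proof}
Put $a=\binom{m-1}{r+1}-1$. If the assertion fails, a very general
hypersurface contains a member of the closed class $\cS_a$. By Theorem
\ref{thm:transfer}, a very general hypersurface $E$ of degree $m$ in
$\PP^{r+1}$ belongs to $\cS_a^{(k)}$. By Lemma \ref{lem:trace}, $A_E$
embeds in $H^r(Z,\Q)$ for some $Z\in\cS_a$. This is impossible, since
$A_E$ is irreducible and $h^{r,0}(A_E)=a+1$.
\end{proof}

A smooth linear section $Y\subset X$ of dimension $r$ has
$s(Y)\le p_g(Y)=\binom{d-1}{r+1}$. So for fixed $n$ and $r$, the minimum
of $s(Y)$ has order exactly $d^{r+1}$. For curves on surfaces, our lower
bound and the upper bound differ asymptotically by a factor of $4$.

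\begin{quest}\label{q}
Is $\sigma(3,d)=\binom{d-1}2-3$ for $d\ge5$? Does $\sigma(n,d)/d^2$ tend
to $1/2$ for every fixed $n$?
\end{quest}

\section{Products of curves and finiteness of maps}\label{sec:prod}

Let $\cP$ be the class of projective surfaces rationally dominated by a
product of two curves. It contains all ruled surfaces.

\begin{lem}\label{lem:P}
The class $\cP$ is closed.
\end{lem}

\begin{proof}
Condition (C1) is clear. Condition (C2) holds because pairs of curves and
graphs of rational maps vary in countably many families.

Let $\cY\to T$ be as in (C3), and let $Y_0$ be a component of a fibre.
After a finite base change there is a dominant rational map
$\mathcal A\times_T\mathcal B\dashrightarrow\cY$ over $T$, where
$\mathcal A$ and $\mathcal B$ are semistable families of curves with
smooth total spaces. The only singularities of the fibre product are
ordinary double points $xy=zw$. Blowing them up gives a smooth threefold
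$\mathcal W\to T$, and every component of a fibre of $\mathcal W$ is
birational to a product of curves.

Choose a prime divisor over $Y_0$ on the normalization of $\cY$, and
extend its valuation to a divisorial valuation $w$ of $\C(\mathcal W)$.
The centre of $w$ on $\mathcal W$ is either a component of a fibre, or has
codimension at least $2$. In the second case the residue field of $w$ is
ruled \cite{Ab}. In both cases it is the function field of a product of
curves, and it is finite over $\C(Y_0)$.
\end{proof}

\begin{thm}\label{thm:prod}
Let $n\ge4$ and $d\ge\frac12(2n-4)!\,(4^{n-3}+4)$. Then no surface
contained in a very general hypersurface of degree $d$ in $\PP^n$ is
dominated by a product of curves.
\end{thm}

\begin{proof}
Suppose the contrary, and take $r=2$ in \eqref{eq:mk}, so that
$m\ge k+4\ge5$. Let $E\subset\PP^3$ be a very general surface of degree
$m$. By Theorem \ref{thm:transfer} and Lemmas \ref{lem:P} and
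\ref{lem:trace}, $A_E$ embeds in $H^2(Z,\Q)$ for some $Z\in\cP$. Since
$A_E$ is irreducible and $A_E^{2,0}\ne0$, it embeds in
$H^1(C_1,\Q)\otimes H^1(C_2,\Q)$ for some smooth projective curves $C_1$
and $C_2$.

We finish with Deligne's argument \cite[\S7]{De1}. The Mumford--Tate group
of $A_E$ is a quotient of that of $H^1(C_1,\Q)\oplus H^1(C_2,\Q)$. Its Lie
algebra therefore has only the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$.
But this Lie algebra contains
$\mathfrak{so}(A_E)\cong(\bigwedge^2A_E)(2)$, which has a non-zero part of
type $(2,-2)$ because $h^{2,0}(A_E)\ge2$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:fin}
Let $X\subset\PP^n$ be a very general hypersurface of degree $d$, with $n$
and $d$ as in Theorem \ref{thm:prod}. Then every complex variety $Y$
admits only finitely many non-constant rational maps to $X$.
\end{cor}

\begin{proof}
Given countably many distinct non-constant maps, their restrictions to a
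very general complete intersection curve in $Y$ are distinct and
non-constant. So we may assume that $Y$ is a smooth projective curve.

By \eqref{eq:CE} and the Riemann--Hurwitz formula, every non-constant map
$f\colon Y\to X$ satisfies $\deg f^*\cO(1)\le2g(Y)-2$. These maps are thus
parametrized by a scheme of finite type. If it were infinite, it would
contain an irreducible curve $B$. By Theorem \ref{thm:prod}, the image of
$Y\times B\to X$ would be a curve, of geometric genus at least $2$ by
\eqref{eq:CE}. Then $Y$ would have infinitely many maps onto this curve,
contrary to the theorem of de Franchis.
\end{proof}

\end{document}
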